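\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\def\Proof{{\sl Proof.}\ }
\def\Z{\mathbb Z}
\def\St{\mathrm{St}}
\def\Aut{\mathrm{Aut}}
\def\IA{\mathrm{IA}}
\def\cG{\mathcal G}
\def\cN{\mathcal N}
\def\cH{\mathcal H}
\def\cQ{\mathcal Q}
\def\cM{\mathcal M}
\def\fa{\mathfrak a}
\def\fb{\mathfrak b}

\title{Finite presentability of IA-automorphism groups of free metabelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the group of IA-automorphisms of a free metabelian group $M_n$ of rank $n\geq 5$ is finitely presented. Equivalently, the kernel of the Magnus representation of $\IA(F_n)$ is the normal closure in $\IA(F_n)$ of a finite set.

It follows that $\Aut(M_n)$ is finitely presented for all $n\geq 5$. This answers Problem (M2) of Baumslag, Myasnikov and Shpilrain in every rank except $4$.
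\end{abstract}

\maketitle

\noindent {\bf Mathematics Subject Classification (2020):} 20F28, 20F05, 20F16, 19C20.

\noindent {\bf Key words:} Automorphism, free metabelian group, finite presentation, Steinberg group.

\tableofcontents

\section{Introduction}

The automorphism group of a free group $F_n$ has been known to be finitely presented since the work of Nielsen \cite{Ni} in 1924. Its subgroup $\IA(F_n)$, which acts trivially on the abelianization, is much harder to describe. Magnus \cite{Ma} found a finite set of generators in 1935. In 1997 Krsti\'c and McCool \cite{KM97} proved that $\IA(F_3)$ is not finitely presented. Day and Putman \cite{DP} gave an infinite presentation of $\IA(F_n)$, and Ershov \cite{Er} recently studied finite presentability of some groups between $\IA(F_n)$ and $\Aut(F_n)$.

Let $M_n=F_n/F_n''$ be the free metabelian group of rank $n$. Bachmuth \cite{Ba} represented $\IA(M_n)$ by matrices over a Laurent polynomial ring. In rank $3$ there are automorphisms that do not lift to $F_3$ \cite{Ch}, and $\Aut(M_3)$ has no finite generating set \cite{BM82}. For $n\geq4$, Bachmuth and Mochizuki \cite{BM85} and Roman'kov \cite{Ro} proved that $\Aut(F_n)\to\Aut(M_n)$ is onto. Hence $\Aut(M_n)$ and $\IA(M_n)$ are finitely generated. The kernel of this map is the kernel of the Magnus representation of $\IA(F_n)$, and it is not finitely generated \cite{Sa}. Ben-Ezra \cite{BE} applied $K$-theory to the congruence kernel of $\IA(M_n)$.

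Problem (M2) in the list of Baumslag, Myasnikov and Shpilrain \cite{BMS} asks whether $\Aut(M_n)$ is finitely presented for $n>3$. We prove the stronger statement that $\IA(M_n)$ is finitely presented, for all $n\geq5$. The rank $4$ is not decided here.

Our starting point is Umirbaev's work \cite{U} on free metabelian Lie algebras. He writes a Chein automorphism, that is, one moving a single variable, as a commutator through a spare variable. This moves an awkward coefficient to a variable where it does no harm. He then factors certain automorphisms $B(h,f,g)$ that move two variables into Chein automorphisms. We apply these two steps to relations instead of generators. The spare variable shows that infinitely many relations between Chein automorphisms follow from finitely many. The factorization extends this to all polynomial families of automorphisms, including the group analogues of $B(h,f,g)$. The remaining relations are controlled by $K_2$.

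Several other ideas are borrowed. Lemma \ref{J} is Voronetsky's root elimination \cite{Vo}, with sequences in place of pro-groups. Clearing denominators by dilation goes back to Quillen and Suslin. The presentation in Lemma \ref{rel} is that of van der Kallen and Tulenbaev \cite{vdK77,Tu}. The induction in Section 6 is modelled on \cite{BM85,BE}. For $n=5$ we need a monic inversion theorem for $4\times4$ matrices, which is not covered by \cite{Tu,Bh}. We prove it by a filtration argument of the kind used for buildings in \cite{DM,BKW}.

Section 2 contains the notation and the precise statements. Section 3 treats relations between Chein automorphisms. Section 4 collects what we need about Steinberg groups. In Section 5 we lift polynomial families to a finitely presented cover of $\IA(M_n)$, and in Section 6 we bound the kernel of this cover.

\section{Automorphisms of $M_n$}

From now on $n\geq5$ and $m=n-1$. We write $w^g=g^{-1}wg$ and $[g,h]=ghg^{-1}h^{-1}$. Put
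\[
R=\Z[t_1^{\pm1},\ldots,t_n^{\pm1}],\qquad y_i=t_i-1,\qquad I=\textstyle\sum_i y_iR .
\]
Let $V=R^n$ be the module of columns, with basis $e_1,\ldots,e_n$, and let $f_1,\ldots,f_n$ be the dual rows. Put $f_0=Y=(y_1,\ldots,y_n)$ and $z_j=f_jz$ for $z\in V$. The Koszul complex shows that $Z=\{z\in V\mid Yz=0\}$ is generated by the columns $\kappa_{ij}=e_iy_j-e_jy_i$.

For an $R$-algebra $A$ let $G(A)=\{g\in GL_n(A)\mid Yg=Y\}$. The Jacobian matrix of Fox derivatives identifies $\IA(M_n)$ with $G=G(R)$ \cite{Ba}. By \cite{Ma,BM85,Ro}, $G$ is generated by the {\em Magnus generators}
\[
D_{ij}=1+\kappa_{ij}f_i\quad(i\neq j),\qquad 1+\kappa_{pq}f_i\quad(i,p,q\text{ distinct}).
\]
The automorphism $D_{ij}$ conjugates the $i$th generator by the $j$th. We have $f_iD_{ij}=t_jf_i$, $D_{ij}\kappa_{ij}=t_j\kappa_{ij}$, and $f_lD_{ij}=f_l$ for $l\neq i,j$. The matrices $D_{ij}$ with a fixed $j$ commute.

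For $0\leq j\leq n$ and $z\in Z$ with $z_j=0$ put $C_j(z)=1+zf_j$. This is a Chein automorphism if $j\neq0$ and an inner automorphism if $j=0$. Multiplying out, we get
\begin{gather}
[C_l(z),C_i(z')]=C_i(zz'_l)\quad\text{if } z_i=0,\label{f1}\\
D_{iq}D_{ip}=D_{ip}D_{iq}C_i(y_i\kappa_{pq}),\label{f2}\\
y_dz=\textstyle\sum_pz_p\kappa_{pd}\quad\text{for } z\in Z.\label{f3}
\end{gather}
Identity (\ref{f1}) is the group form of the commutator in \cite[Theorem 1]{U}.

\begin{theorem}\label{t1}
The group $\IA(M_n)$ is finitely presented for all $n\geq5$.
\end{theorem}

The groups $GL_n(\Z)=\Aut(M_n)/\IA(M_n)$ are finitely presented, and $\mathrm{Inn}(M_n)$ and $\IA(F_n)$ are finitely generated. This gives two corollaries.

\begin{corollary}
The groups $\Aut(M_n)$ and $\mathrm{Out}(M_n)$ are finitely presented for all $n\geq5$.
\end{corollary}

\begin{corollary}
For $n\geq5$ the kernel of the Magnus representation is the normal closure in $\IA(F_n)$ of finitely many elements.
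\end{corollary}

Let $F$ be the free group on the Magnus generators. Enumerate the kernel of $F\to G$, and let $G_L$ be the quotient of $F$ by the first $L$ relators. Let $\cG$ be the group of sequences $(w_\nu)$ in $F$, where a sequence is trivial if there is an $L$ such that $w_\nu=1$ in $G_L$ for all $\nu\geq L$. The constant sequences form a copy of $G$ in $\cG$. If $g\in G$ and $\sigma$ is a sequence of integers, then $g^\sigma\in\cG$ is well defined.

\begin{lemma}\label{diag}
Let $\Xi_1\supseteq\Xi_2\supseteq\ldots$ be sets and let $w:\Xi_1\to F$ be a map. Suppose that $(w(\xi_\nu))=1$ in $\cG$ whenever $\xi_\nu\in\Xi_\nu$ for all $\nu$. Then there is an $L$ such that $w(\xi)=1$ in $G_L$ for all $\xi\in\Xi_L$.
\end{lemma}
\Proof Otherwise choose $\xi_\nu\in\Xi_\nu$ with $w(\xi_\nu)\neq1$ in $G_\nu$. This sequence is nontrivial in $\cG$. $\Box$

\section{Chein automorphisms}

Fix $c\in\{1,\ldots,n\}$ and write $y=y_c$. For $a\neq c$ put
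\[
\Omega=\{1,\ldots,n\}\setminus\{a,c\},\qquad W=\bigoplus_{j\in\Omega\cup\{0\}}Rf_j .
\]
Thus $|\Omega|\geq3$. Let $\Gamma=\Gamma_a$ be generated by all $D_{jq}$ with $j\in\Omega$ and all $C_j(r\kappa_{pq})$ with $j\in\Omega\cup\{0\}$, $p\neq j$, $q\in\{a,c\}$ and $r\in R$. This group fixes $\kappa_{ac}$ and preserves $W$. Let $\Gamma^i$ be the stabilizer of $f_i$ in $\Gamma$.

\begin{lemma}\label{spare}
Let $i\in\Omega$, $D=D_{id}$, and let $w\in\cG$ commute with $\Gamma^i$. Let $g=1+zf_j\in G$, where $j\neq i$ and $z_i=0$. Suppose that $g\in\Gamma$ or $z=\kappa_{pq}$. Then $w^{gD^\sigma}=w^{D^\sigma g}$ for every sequence of integers $\sigma$.
\end{lemma}
\Proof If $j\neq d$, then $g$ commutes with $D$. Let $j=d$. Then $gDg^{-1}=DC_i(-y_iz)$, and $C_i(y_iz)\in\Gamma^i$ because $g\in\Gamma$ or by (\ref{f2}).

Let $\Gamma'$ be the union of the finitely generated subgroups of $\Gamma^i$ normalized by $D$. It is a group, and it contains the centralizer of $D$ in $\Gamma^i$. It is enough to show that $C_i(y_iz)\in\Gamma'$. Indeed, for large $L$ all elements $gD^sg^{-1}D^{-s}$, $s\in\Z$, then lie in one finitely generated subgroup of $G_L$ that commutes with almost all terms of $w$.

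We make two observations. First, $C_i(z')^D=C_i(z')C_i(y_dz')$. So an element $C_i(z')$ of $\Gamma$ lies in $\Gamma'$ as soon as $C_i(y_dz')$ does. Second, if $p\in\Omega\setminus\{i,d\}$, then every element $C_i(r\kappa_{pd})$ of $\Gamma$ lies in $\Gamma'$. This is because $D$ commutes with $D_{pd}\in\Gamma^i$ and acts on this element as $D_{pd}^{-1}$ does.

By (\ref{f3}) it remains to show that $C_i(y_iz_p\kappa_{pd})\in\Gamma'$ for $p\neq i,d$. If $p\in\Omega$, this element equals $[D_{pd},C_i(y_iz)]\in\Gamma$, and the second observation applies. If $p\in\{a,c\}$, it is a generator of $\Gamma$. Choose a spare index $l\in\Omega\setminus\{i,d\}$. By (\ref{f1}),
\[
C_i(y_dy_iz_p\kappa_{pd})=[C_l(z_p\kappa_{pd}),C_i(y_i\kappa_{ld})].
\]
The first entry lies in $\Gamma^i$ and commutes with $D$. The second lies in $\Gamma$ by (\ref{f2}), hence in $\Gamma'$. The first observation finishes the proof. $\Box$

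Call a homomorphism $\lambda:y^NW\to\cG$ {\em admissible} if $\lambda(v)^g=\lambda(vg)$ for all $g\in\Gamma$.

\begin{lemma}\label{step}
Let $\lambda:y^NW\to\cG$ be admissible, let $1\leq d\leq n$, and let $\sigma$ be a sequence of integers. There is an admissible $\mu:y^{N+4}W\to\cG$ such that
\[
\mu(bf_i)=\lambda(bf_i)^{D_{id}^\sigma}\quad\text{for } i\in\Omega\setminus\{d\}.
\]
If $\lambda':y^NW\to\cG$ is admissible and its image commutes with that of $\lambda$, then $\lambda'(y^{N+4}W)$ commutes with the image of $\mu$.
\end{lemma}
\Proof $(a)$ Put $\Omega'=\Omega\setminus\{d\}$, so that $|\Omega'|\geq2$. Let $W'$ be spanned by the $f_i$ with $i\in\Omega'$, and let $D=\prod_{i\in\Omega'}D_{id}$. Define $\mu(v)=\lambda(v)^{D^\sigma}$ on $y^NW'$. This agrees with the formula in the statement. We claim that
\begin{equation}\label{f4}
\mu(bf_i)^g=\mu(bf_ig)
\end{equation}
if $g=1+zf_j\in\Gamma$, $i\in\Omega'\setminus\{j\}$, and either $z_i=0$ or $j\in\Omega'$.

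For $z_i=0$ this is Lemma \ref{spare}. Let $j\in\Omega'$. As $D$ acts on $W'$ by the scalar $t_d$, the commutator $[g,D]$ has the form $1+z'f_j$ and fixes $f_i$. Hence it commutes with $D_{id}$. So $gDg^{-1}=hD_{id}$, where $h\in\Gamma^i$ commutes with $D_{id}$. Thus $gD^\sigma g^{-1}$ and $D^\sigma$ act on $\lambda(bf_i)$ in the same way, which gives (\ref{f4}).

$(b)$ For $i\in\Omega'$ let $W_i\subset W$ be spanned by the $f_j$ with $j\neq i$. For $v\in W_i$ put
\[
U_i(v)=1+\kappa_{ic}v\in\Gamma,\qquad \delta_i(b,v)=\mu(bf_i)^{-1}\mu(bf_i)^{U_i(v)}.
\]
The matrix $U_i(v)$ sends $f_i$ to $f_i+yv$ and fixes $W_i$.

Let $i\neq l$ lie in $\Omega'$, and let $v\in Rf_j$ with $j\notin\Omega'$. Apply both sides of
\[
U_i(rf_l)U_l(v)=U_l(v)U_i(rf_l)U_i(ryv)
\]
to $\mu(bf_i)$. By (\ref{f4}), the elements $\delta_i(\cdot,Rf_j)$ commute with $\mu(y^NRf_l)$, and we obtain
\[
\delta_l(bry,v)=\delta_i(b,ryv).
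\]
It follows that $\delta_l(br,v)=\delta_l(b,rv)$ for $b\in y^{N+1}R$, and then that $\delta_l(b,v)=\delta_i(b,v)$ for $b\in y^{N+2}R$. So we may define
\begin{equation}\label{f5}
\mu(byv)=\delta_i(b,v)\qquad(b\in y^{N+2}R,\ v\in Rf_j)
\end{equation}
using any $i\in\Omega'$. By (\ref{f4}), this formula also holds for $j\in\Omega'\setminus\{i\}$.

If $j,j'\notin\Omega'$, then $\delta_l(b,f_j)$ commutes with $\mu(y^NRf_i)$ and with $U_i(Rf_{j'})$. Hence all the elements defined so far commute, and $\mu$ extends to a homomorphism on $y^{N+3}W$.

$(c)$ We show that $U_i(r'f_{j'})$ centralizes $\mu(byrf_j)$ for all $j,j'\neq i$ and $b\in y^{N+2}R$. Since $U_i(rf_j)$ and $U_i(r'f_{j'})$ commute, (\ref{f5}) shows that this statement is symmetric in $j,j'$. It holds by $(b)$ if $j,j'\notin\Omega'$, and by (\ref{f4}) if $j\in\Omega'$ and $j'\neq j$. For $j=j'\in\Omega'$ apply (\ref{f4}) to $U_i((r+r')f_j)$. Thus $\mu$ is equivariant on $y^{N+3}W$ under all $U_i(v)$.

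Let $g=1+zf_j$ be a generator of $\Gamma$. If $j\notin\Omega'$, then $z$ has at most one nonzero coordinate in $\Omega'$. So in all cases (\ref{f4}) holds for some $i\in\Omega'\setminus\{j\}$. We have $U_i(v)^g=U_i(vg)$ for $v\in W_i$. Hence $\mu(u)^g=\mu(ug)$ holds for $u=bf_i$ and for $u=bf_iU_i(v)=bf_i+byv$, where $b\in y^{N+3}R$. Therefore $\mu$ is admissible on $y^{N+4}W$.

$(d)$ Take $i\neq l$ in $\Omega'$. The element $\lambda'(bf_l)$ commutes with the image of $\lambda$, with $D_{id}$, and with all $U_i(v)$. So it centralizes $\mu(y^{N+4}W)$. This centralizer is $\Gamma$-invariant. Applying the $U_l(v)$, we see that it contains $\lambda'(y^{N+1}W)$. $\Box$

Over $R[1/y]$, the rows $f_j$ with $0\leq j\leq n$, $j\neq c$, form a basis. Its dual basis consists of $u_0=e_c/y$ and $u_i=\kappa_{ic}/y$. For $i\neq0,c$ and $j\neq i,c$ put $e_{ij}(b)=1+bu_if_j$. For $b\in yR$ this matrix lies in $G$. The {\em Steinberg relations} are
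\begin{gather*}
x_{ij}(b)x_{ij}(b')=x_{ij}(b+b'),\qquad [x_{ij}(b),x_{jl}(b')]=x_{il}(bb')\quad(i\neq l),\\
[x_{ij}(b),x_{kl}(b')]=1\quad(i\neq l,\ j\neq k).
\end{gather*}
We abbreviate $\prod_ix_{ij}(b_i)$ to $x_j(\sum_iu_ib_i)$.

\begin{lemma}\label{roots}
For some $L$ and $N$ the matrices $e_{ij}(b)$, $b\in y^NR$, have lifts $x_{ij}(b)\in G_L$ satisfying the Steinberg relations. Moreover, for each Magnus generator $g$ there are distinct $i,j,l\neq0,c$ such that $f_jg=f_j$, $f_lg=f_l$, and
\begin{equation}\label{f6}
x_{ij}(b)^g=x_j(g^{-1}u_ib)\quad\text{for all } b\in y^{2N+2}R.
\end{equation}
\end{lemma}
\Proof Fix $a$. The map $\lambda_0(v)=1+\kappa_{ac}v\in G$ is admissible. Given a sequence $\alpha$ in $\Z^n$, apply Lemma \ref{step} for $d=1,\ldots,n$, with $\sigma$ the $d$th coordinate of $\alpha$. We obtain an admissible $\lambda_\alpha$ lifting $v\mapsto1+t^\alpha\kappa_{ac}v$. The defining formulas give $\lambda_{\alpha+\beta}(v)=\lambda_\alpha(t^\beta v)$ for constant $\beta$. Applying the last statement of Lemma \ref{step} $2n$ times, we see that all the groups $\lambda_\alpha(y^{8n}W)$ commute.

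The element $\lambda_\alpha(y^{8n}f_j)$ is a fixed word in constants and in powers $D_{id}^{\alpha_d}$. Hence Lemma \ref{diag} gives, for large $L$, a homomorphism
\[
\ell_a:y^{8n}W\to G_L
\]
that lifts $v\mapsto1+\kappa_{ac}v$. It sends $y^{8n}t^\alpha f_j$ to the value of this word at $\alpha\in\Z^n$. By the same lemma, $\ell_a$ is equivariant under any given finite set of lifts of elements of $\Gamma_a$ once $L$ is large. It is then equivariant under the subgroup they generate. Put $N=8n+1$ and $x_{aj}(b)=\ell_a(by^{-1}f_j)$.

Let $a'\neq a,c$ and $j\neq a'$. In (\ref{f5}) we can always choose $i\neq a'$. So the word for $\lambda_\alpha(y^{8n}f_j)$ can be chosen with all its letters in $\Gamma_{a'}$. For large $L$, all $x_{aj}(b)$ therefore lie in a finitely generated subgroup under which $\ell_{a'}$ is equivariant. This gives the Steinberg relations between $x_{a'k}$ and $x_{aj}$. Together with the commutativity of the images of the $\ell_a$, these are all the Steinberg relations.

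Let $g=1+\kappa_{pq}f_r$, where $p=r$ is allowed, and choose distinct $j,l\notin\{0,p,q,c\}$.

{\em Case 1.} Let $r\neq c$. If $g=D_{rq}$, choose $i\notin\{0,j,l,c,r\}$. Otherwise choose $i\in\{p,q\}\setminus\{c\}$. Then $g\in\Gamma_i$, and (\ref{f6}) follows from the equivariance of $\ell_i$.

{\em Case 2.} Let $r=c$. First take any $i\neq0,j,c$ and $b=y^{N+1}t^\alpha$ with $\alpha_j=0$. For $\alpha=0$, (\ref{f6}) is a single relation of $G$. Conjugate it successively by the $D_{jd}^{\alpha_d}$. By Lemmas \ref{spare} and \ref{diag}, it holds in some $G_L$ for all such $\alpha$. The same is true with $l$ in place of $j$.

Now let $i\neq0,j,l,c$ and let $\alpha$ be arbitrary. Then
\[
x_{ij}(y^{2N+2}t^\alpha)=[x_{il}(y^{N+1}t_j^{\alpha_j}),\,x_{lj}(y^{N+1}t^\alpha t_j^{-\alpha_j})].
\]
We know how $g$ acts on both entries. The Steinberg relations give $[x_l(w),x_j(w')]=x_j(w\cdot f_lw')$ if $f_jw=0$. This proves (\ref{f6}) for monomials, and both sides are additive in $b$. $\Box$

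\section{Steinberg groups}

Rings are commutative, and $m\geq4$. The group $\St_m(A)$ is defined by the Steinberg relations with indices $1,\ldots,m$; here $A$ need not have a unit. The kernel of $\St_m(A)\to E_m(A)$ is $K_2(m,A)$. For an ideal $\fa$, the groups $GL_m(A,\fa)$, $SL_m(A,\fa)$ and $\St_m(A,\fa)$ are the kernels of reduction modulo $\fa$. The group $E_m(A,\fa)$ is the normal closure in $E_m(A)$ of the $e_{ij}(\fa)$. We use the following known results.

\begin{itemize}
\item[(S1)] $E_m(A,\fa)$ is normal in $GL_m(A)$ and contains $[GL_m(A,\fa),E_m(A)]$. For polynomial and Laurent polynomial rings over $\Z$ we have $SL_m=E_m$ \cite{Su,Va}.
\item[(S2)] $K_2(m,A)$ is central in $\St_m(A)$. Conjugation lifts to an action of $GL_m(A)$ on $\St_m(A)$, natural in $A$ and extending the inner action. The conjugate of $\prod_{j>1}x_{1j}(v_j)$ by $g$ depends only on $g^{-1}e_1$ and $(0,v_2,\ldots,v_m)g$ \cite{vdK77}.
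\item[(S3)] $K_2(m,A)=K_2(A)$ if $A$ is Noetherian of dimension at most $1$ \cite{vdK76}.
\item[(S4)] An element of $\St_m(A[X],(X))$ is trivial if it is trivial over $A_{\mathfrak m}[X]$ for all maximal ideals $\mathfrak m$ \cite{LS}.
\item[(S5)] Let $a,b$ be comaximal elements of a domain $A$. An element of $K_2(m,A_a)$ that dies over $A_{ab}$ comes from an element of $K_2(m,A)$ that dies over $A_b$ \cite{LSV}.
\item[(S6)] $\St_m(A)$ is finitely presented if $A$ is a finitely presented unital ring \cite{KM99}.
\end{itemize}

\begin{lemma}\label{monic}
Let $A$ be a Noetherian domain and let $f\in A[X]$ be monic. If $w\in K_2(m,A[X])$ dies over $A[X]_f$, then $w\in K_2(m,A)$.
\end{lemma}
\Proof For $m\geq5$ see \cite[Corollary 5.2]{Tu}. Let $m=4$. Applying (S4) to $w\,w(0)^{-1}$, we may assume that $A$ is local. The notation in this proof is independent of the rest of the paper.

$(a)$ {\em The complex.} Let $A\langle X\rangle$ be the localization of $A[X]$ at all monic polynomials. Let $A_\infty$ be its local subring of fractions $g/h$ with $h$ monic and $\deg g\leq\deg h$. A {\em lattice} is a module $\Lambda=gA_\infty^4$ with $g\in GL_4(A\langle X\rangle)$. Consider the complex whose vertices are lattices up to powers of $X$. Its simplices are the chains $\Lambda\subset\Lambda'\subset\ldots\subset X\Lambda$ that give a flag of direct summands of $X\Lambda/\Lambda\cong A^4$. Let $\Delta$ be the component of $A_\infty^4$.

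Gluing $\Lambda$ to $A[X]^4$ at infinity gives a vector bundle on $\mathbb P^1_A$. Its closed fibre is $\bigoplus\mathcal O(d_i)$ with $d_1\geq\ldots\geq d_4$. Define the {\em type} of $\Lambda$ as
\[
(p,q,r)=(d_1-d_2,\ d_2-d_3,\ d_3-d_4).
\]
Adjacent vertices have different types, since their degrees differ modulo $4$.

Choose a basis $e_1,\ldots,e_4$ of $X\Lambda/\Lambda$ whose reduction is adapted to this splitting, with dual basis $f_1,\ldots,f_4$. The {\em position} of a direct summand is the set $S\subset\{1,2,3,4\}$ of jumps of its reduction relative to the flag $\langle\bar e_1,\ldots,\bar e_i\rangle$. Automorphisms of the closed fibre induce all invertible upper triangular matrices. So the degrees of the corresponding neighbour of $\Lambda$ are obtained by adding $1$ to the $d_i$ with $i\in S$.

Let $\Delta_0$ be the full subcomplex on the vertices with $p+q+r\leq1$. Order the remaining types by $h=p+q+r$. For a fixed $h$, take first those with $q\leq1$, in the order $2p+q=2,3,\ldots,2h,1,0$. Then take the others in lexicographic order of $(q,p)$.

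Let $\Sigma$ be the part of the link of $\Lambda\notin\Delta_0$ spanned by earlier vertices. It contains the full subcomplex $\Sigma_0$ on the generic positions $4,34,234$. The rule for degrees gives the following list of its other positions.
\[
\begin{array}{l|l}
\text{type}&\text{other positions}\\ \hline
q\geq2&3,\ 134,\ \text{and some of }24,\ 23,\ 14\\
(p,0,r),\ p\geq2&24,\ 3,\ 23,\ 2\\
(p,1,r),\ p\geq2&24,\ 3,\ 23\\
(1,1,r),\ r\geq1&24,\ 3\\
(1,0,r)&24\\
(0,1,r)&24,\ 134,\ 14\\
(0,0,r)&24,\ 134,\ 14,\ 124\\
(1,1,0)&3
\end{array}
\]
Add these positions to $\Sigma_0$ in the order listed. A new plane is attached along a complete bipartite graph with both parts nonempty. A new line or hyperplane is attached along the graph of generic points and lines of a projective plane over $A$, possibly with further vertices adjacent to it. That graph is connected, because the unitriangular $3\times3$ group is generated by its two simple root groups. Hence $\pi_1(\Sigma_0)\to\pi_1(\Sigma)$ is onto, and $\Sigma$ is connected if $\Sigma_0$ is.

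$(b)$ {\em The links.} The upper unitriangular group $U$ acts on $\Sigma$. It acts on $\Sigma_0$ with one triangle as a strict fundamental domain, and the vertex stabilizers generate it. So $\Sigma_0$ is connected. Let $\widehat U$ be the group of lifts of elements of $U$ to the universal cover of $\Sigma_0$, and fix a lift of the star of the plane $P=\langle e_3,e_4\rangle$.

Consider the matrices $1+uf$ with $u\in\langle e_1,e_2\rangle$ and $f\in\langle f_3,f_4\rangle$. Those with $u=e_2+be_1$ form a group fixing the hyperplane $P+Au$. It lifts to a subgroup $N_b\subset\widehat U$ fixing the lifted hyperplane. Similarly, those with $f=f_3+bf_4$ lift to a subgroup fixing the lift of the line $P\cap\ker f$. The two kinds of lifts agree where both are defined, since the line and the hyperplane are adjacent.

Using $f=f_3$ and $f=f_3+f_4$, we see that every $N_b$ lies in $\langle N_0,N_1\rangle$. The lifted stabilizer of $P$ permutes the $N_b$ and generates $\widehat U$ together with them. Consequently $\pi_1(\Sigma_0)=[N_0,N_1]$.

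Suppose that $\Sigma$ contains the position $24$. Let $f=f_3$ or $f_3+f_4$. The plane $Ae_2+(P\cap\ker f)$ is fixed by $N_0$ and by all $1+uf$. It spans a triangle with $P\cap\ker f$ and $P+Ae_2$. So the lifts fix a common vertex of the universal cover of $\Sigma$, and therefore commute there. Thus $\Sigma$ is simply connected.

Suppose that $\Sigma$ contains the positions $3$ and $134$. Then the two kinds of lifts to the universal cover of $\Sigma$ are defined for all unimodular $u$ and $f$, respectively. Write $x_{ij}(b)$ for the lift of $1+be_if_j$. Expanding the lift of $1+(e_2+ae_1)(f_3+bf_4)$ in two ways, we get
\[
x_{23}(1)x_{13}(a)x_{24}(b)x_{14}(ab)=x_{23}(1)x_{24}(b)x_{13}(a)x_{14}(ab).
\]
So $x_{13}$ commutes with $x_{24}$, and by symmetry $x_{14}$ commutes with $x_{23}$. Again $\Sigma$ is simply connected. Only the type $(1,1,0)$ is left.

$(c)$ {\em A cover of $\Delta_0$.} Since all the $\Sigma$ are connected, so is $\Delta_0$. For a vertex of $\Delta_0$, the endomorphism bundle of the closed fibre has $H^1=0$, so the bundle splits over $A$. The neighbours in $\Delta_0$ are the summands transversal to the part of top degree. The automorphisms of the bundle act transitively on flags of such summands with given dimensions.

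Let $\Lambda_a$, $0\leq a\leq3$, be obtained from $A_\infty^4$ by multiplying the first $a$ basis vectors by $X$. Its stabilizer in $SL_4(A[X])$ is generated by constant matrices and the $e_{ij}(AX)$ with $i\leq a<j$. These stabilizers generate $E_4(A[X])$. Hence the simplex $\{\Lambda_a\}$ is a strict fundamental domain for $E_4(A[X])$ on $\Delta_0$.

The stabilizers lift compatibly to $\widetilde E=\St_4(A[X])/K_2(4,A)$. Indeed, lift the constant matrices by $\St_4(A)/K_2(4,A)=SL_4(A)$, and lift $e_{ij}(bX)$ to $x_{ij}(bX)$. We obtain an $\widetilde E$-equivariant regular cover of $\Delta_0$ with group $C=K_2(4,A[X])/K_2(4,A)$.

$(d)$ {\em Extension to $\Delta$.} We extend this cover one type at a time. If it is trivial over $\Sigma$, it extends uniquely over $\Lambda$, and so does the action. By $(b)$ we need only consider $(d_i)=(2,1,0,0)$.

Let $\mathcal E$ be the bundle of such a vertex. The closed fibres of $\mathcal E(-1)$ and $\mathcal E^\vee(1)$ have $H^1=0$, so their sections lift. Hence there are a split embedding $u:\mathcal O(1)\to\mathcal E$ and maps $\phi_3,\phi_4:\mathcal E\to\mathcal O(1)$ with $\phi_iu=0$, whose values at infinity may be taken as $e_2,f_3,f_4$. Each $\tau_0\in N_0$ then acts on $\Sigma$ as an automorphism $\tau=1+u\phi$ of $\mathcal E$.

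Let $\tau_1\in N_1$. The hyperplanes $H=P+Ae_2$ and $H'=\tau_1H$ contain $e_2$. They are vertices of $\Delta_0$ with degrees $(2,2,1,1)$, fixed by $\tau$, and in both of them $u$ spans a summand $\mathcal O(2)$. So each has the form $g\Lambda_2$, where $g\in E_4(A[X])$ has first column $u$. By (S2), one and the same lift of $\tau$ to $\widetilde E$ fixes the fibres over $H$ and $H'$ pointwise.

If $\gamma$ is a path from $H$ to $H'$ in $\Sigma$, the loop $\tau(\gamma)\gamma^{-1}$ therefore has trivial monodromy. Up to conjugation and inversion, this loop represents $[\tau_0,\tau_1]$. So the cover is trivial over $\Sigma$. We obtain an $\widetilde E$-equivariant cover $\widetilde\Delta\to\Delta$ with group $C$.

$(e)$ {\em Conclusion.} The diagonal lattices span a Euclidean apartment in $\Delta$. Lift it to the universal cover $\widehat\Delta$. Each $e_{ij}(b)$, $b\in A\langle X\rangle$, fixes a half-apartment. Let $x_{ij}(b)$ act on $\widehat\Delta$ by the lift that fixes the lifted half-apartment. The half-apartments involved in any Steinberg relation have a common point. So we get an action of $\St_4(A\langle X\rangle)$.

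The map $\widehat\Delta\to\widetilde\Delta$ matching the lifts of the simplex $\{\Lambda_a\}$ is equivariant under $x_{ij}(A)$ and $x_{14}(AX)$, since these elements fix the lift of $\Lambda_0$ or $\Lambda_1$ in both covers. They generate $\St_4(A[X])$. As $w$ acts trivially on $\widehat\Delta$, its class in $C$ is trivial. $\Box$

We will use the following {\em rewriting}. Let $s$ be a finite set of variables. An element of $\St_m(A[s],(s))$ is a product of conjugates of elements $x_{ij}(b)$ with $b\in(s)$. Substitute $\rho^qs$ for $s$, where $\rho$ is a new variable and $q$ is a large power of $2$. Remove the conjugating letters one by one using the Steinberg relations. When the letter is $x_{ji}$, first replace $x_{ij}(\rho^{2r}p)$ by $[x_{il}(\rho^rp),x_{lj}(\rho^r)]$. The result is a word in letters $x_{ij}(\rho p)$ with $p\in A[s,\rho]$.

Put $R_k=\Z[t_1^{\pm1},\ldots,t_k^{\pm1}]$. For $m\geq5$, the stability statements in the next proof are in \cite{Tu,Bh}.

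\begin{lemma}\label{K2}
$(a)$ The group $SL_m(R_k)$ is finitely presented.

$(b)$ If $A$ is a localization of a polynomial ring over $\Z$, then
\[
\St_m(A[s],(s))\to SL_m(A[s],(s))
\]
is an isomorphism.
\end{lemma}
\Proof Call a ring $A$ stable if $K_2(m,A)\to K_2(A)$ is injective. We show that polynomial and Laurent polynomial rings over any Noetherian domain $A_0$ of dimension at most $1$ are stable. We use induction on the number of variables, starting from (S3).

Write the ring as $A[X]$ or $A[X^{\pm1}]$ with $A$ stable, and let $w$ be in the kernel. In the first case localize $A_0[X]$ at all monic polynomials. In the second case localize $A_0[X^{\pm1}]$ at all monic polynomials with constant term $1$. Each prime of height $2$ contains such a polynomial, so the localization has dimension at most $1$. By induction, $w$ dies after inverting one such polynomial $f$. In the second case, (S5) shows that $w$ comes from an element of $K_2(m,A[X])$ that dies over $A[X]_f$. In both cases $w\in K_2(m,A)$ by Lemma \ref{monic}. Since $A$ is a retract, $w=1$.

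By the fundamental theorem of $K$-theory, $K_2(R_k)$ is finitely generated. So $(a)$ follows from (S1) and (S6). Likewise $K_2(m,A_1)=K_2(m,\Z)$ for every polynomial ring $A_1$ over $\Z$.

Let $A$ be a localization of $A_1$. Any given element of $SL_m(A[s],(s))$ or $\St_m(A[s],(s))$ comes from $A_1[s]$ after a substitution $s\mapsto as$, where $a\in A_1$ is invertible in $A$. For the Steinberg group this follows from the rewriting. The substitution is an automorphism of $A[s]$. So surjectivity in $(b)$ follows from (S1), and injectivity follows from $K_2(m,A_1[s])=K_2(m,A_1)$. $\Box$

\begin{lemma}\label{J}
Let $J$ be an ideal of $A$ such that each finite subset of $J$ lies in $\rho J$ for some non-zero-divisor $\rho\in J$. Then
\[
\St_m(A\ltimes J)=\St_m(J)\rtimes\St_m(A).
\]
\end{lemma}
\Proof First we show that the generators $x_{12}$, and the relations involving them, can be removed from the presentation of $\St_m(J)$. Work in the group with the smaller presentation. We use the identity $[[u,v],w]=[u,[v,w]]$. It is valid if $[u,w]=1$ and $[v,w]$ commutes with $[u,v]$ and $w$.

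Put $\{a,b\}_l=[x_{1l}(a),x_{l2}(b)]$ for $l\geq3$. The identity gives $\{ab,b'\}_l=\{a,bb'\}_{l'}$ for $l\neq l'$. Writing $b$ as a product and applying this twice, we get the same for $l=l'$. Extracting a common factor $\rho$ shows that $\{a,b\}_l$ depends only on $ab$. Denote it by $x_{12}(ab)$.

This element commutes with $x_{ij}$ for $i\neq2$, $j\neq1$. If $i=1$ or $j=2$, choose $l\neq i,j$. Otherwise take $l=j$; conjugation then multiplies $x_{j2}$ by an element $x_{i2}$, which commutes with $x_{1j}$. Hence $x_{12}$ is additive. Its relations with $x_{2j}$ and $x_{j1}$ follow from the identity, using $l\neq j$.

For $b\in A$, define the action of $x_{21}(b)$ on the remaining generators by the Steinberg formulas. The roots in any remaining relation, together with $(2,1)$, lie in one positive system. Unitriangular subgroups embed in $GL_m$, so the relation is preserved. The action is additive in $b$. Define the actions of all $x_{ij}(b)$ in the same way.

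A Steinberg relation between these automorphisms can be checked on the root groups outside the linear span of its roots, since those generate $\St_m(J)$. This is again a calculation in a unitriangular group. So $\St_m(A)$ acts on $\St_m(J)$. The map $x_{ij}(b,a)\mapsto x_{ij}(a)x_{ij}(b)$ respects the Steinberg relations and has the evident inverse. $\Box$

\begin{lemma}\label{rel}
Let $k\geq1$, $\fb=I^N\cap R_k$ and $E=SL_m(R_k)$.

$(a)$ The group $\Pi=SL_m(R_k,(y_k))/E_m(R_k,y_k\fb)$ is polycyclic.

$(b)$ Let $H$ have generators $\langle u,v\rangle$, where $u\in\fb^m$, $v$ is a row of a matrix in $E$, and $vu=0$. Let its relations be
\begin{gather*}
\langle u+u',v\rangle=\langle u,v\rangle\langle u',v\rangle,\\
\langle u,v\rangle^{\langle u',v'\rangle}=\langle h^{-1}u,vh\rangle,\quad\text{where } h=1+y_ku'v',\\
\langle u,v+rv'\rangle=\langle u,v\rangle\langle ru,v'\rangle .
\end{gather*}
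In the last relation $v,v'$ are distinct rows of one matrix in $E$, $vu=v'u=0$, and $r\in R_k$. Then the kernel of $H\to E$, $\langle u,v\rangle\mapsto1+y_kuv$, is a finitely generated abelian group.
\end{lemma}
\Proof $(a)$ Put $\bar E=E/E_m(R_k,y_k\fb)=\Pi\rtimes SL_m(R_{k-1})$. The filtration by the ideals $y_k(I^j\cap R_k)$ shows that $SL_m(R_k,(y_k))/SL_m(R_k,y_k\fb)$ is polycyclic. By Lemma \ref{K2}, $E/SL_m(R_k,y_k\fb)$ is therefore finitely presented. The finitely generated group $\bar E$ maps onto it, with central kernel by (S1). This kernel is thus finitely generated, and $(a)$ follows.

$(b)$ The group $E$ acts on $H$, and the second relation makes $H\to E$ a crossed module. The relations give a surjection
\[
\St_m(R_k\ltimes y_k\fb)\to H\rtimes E,\qquad x_{ij}(r,y_kb)\mapsto\langle e_ib,f_j\rangle e_{ij}(r).
\]
The kernel $C$ of $H\to E$ is the image of $K_2(m,R_k\ltimes y_k\fb)$. By (S2), it is abelian and $E$ acts trivially on it. Also $H=[H,E]$.

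By Loday's theorem on relative central extensions \cite{Lo} (see also \cite{BL}), the kernel of such a crossed module is a quotient of the relative homology group in the exact sequence
\[
H_3(E)\to H_3(\bar E)\to H_3(\bar E,E)\to H_2(E).
\]
The last group is finitely generated by Lemma \ref{K2}. The image of the first map contains $H_3(SL_m(R_{k-1}))$. So its cokernel is filtered by subquotients of the groups $H_p(SL_m(R_{k-1}),H_{3-p}(\Pi))$ with $p\leq2$. They are finitely generated by $(a)$ and Lemma \ref{K2}. $\Box$

\begin{lemma}\label{bi}
Let $P=R[\xi,s]$, where $\xi$ is a finite set of variables and $s$ is one variable. If $h(\xi,s)\in SL_m(P)$ is trivial modulo $s$ and modulo $y_k$, then $h(\xi,s^2)\in E_m(P,(y_ks))$.
\end{lemma}
\Proof By Lemma \ref{K2}, $h(\xi,s^2)$ is a product of matrices $e_{ij}(s^2b)^\gamma$ with $\gamma\in E_m(P)$. They lie in the commutator subgroup of $E_m(P,(s))$. By (S1) and the three subgroup lemma, they commute with $GL_m(P,(y_k))$ modulo $E_m(P,(y_ks))$. Modulo the latter group we may therefore put $t_k=1$ in every $b$ and $\gamma$. The product then becomes $1$. $\Box$

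\section{Polynomial families}

Fix $c$ and write $y=y_c$ again. For an $R[1/y]$-algebra $A$, the basis $u_j$ identifies $G(A)$ with $A^m\rtimes GL_m(A)$. The group $S(A)=A^m\rtimes\St_m(A)$ is defined by the Steinberg relations with the indices of Lemma \ref{roots}. By (S2), $G(A)$ acts naturally on $S(A)$, and the kernel of $S(A)\to G(A)$ is central.

Let $\mathcal R$ be the ring of sequences in $R$, modulo those that are eventually zero. The ideal $J=\bigcap_Ny^N\mathcal R$ of $\mathcal A=\mathcal R[1/y]$ satisfies the condition of Lemma \ref{J}. So $S(J)$ is the kernel of $S(\mathcal A\ltimes J)\to S(\mathcal A)$, and $G$ acts on it. Lemma \ref{roots} gives a homomorphism $\varphi:S(J)\to\cG$.

\begin{lemma}\label{equi}
The homomorphism $\varphi$ is $G$-equivariant.
\end{lemma}
\Proof Let $G'$ be the subgroup of $G$ under which $\varphi$ is equivariant. It contains all $e_{kl}(y^NR)$, with $N$ as in Lemma \ref{roots}. This follows from the Steinberg relations, since the $x_{ij}(J)$ with $(i,j)\neq(l,k)$ generate $S(J)$.

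Let $g$ be a Magnus generator. For the sequence $b=(y^\nu)$, the element $x_{kl}(b)^g$ is a word in the $x_{ij}(J)$. Comparing the $\nu$th terms of the matrices, we get $e_{kl}(y^\nu)^g\in G'$ for large $\nu$. Hence the subgroup
\[
\{w\in S(J)\mid\varphi(w^g)=\varphi(w)^g\}
\]
is invariant under all $e_{kl}(y^\nu)$.

Take $i,j,l$ from Lemma \ref{roots}. In $S(\mathcal A\ltimes J)$ we have $x_{ij}(b)=[x_{il}(b),x_{lj}(1)]$, and a commutator depends only on the matrices of its entries. So (\ref{f6}) holds in $S(J)$ too, and our subgroup contains $x_{ij}(J)$. Since $y^\nu J=J$, commutators with the $e_{kl}(y^\nu)$ give all the other generators. $\Box$

Let $\xi$ and $s$ be finite sets of variables. A {\em family} is a matrix $g(\xi,s)\in G(R[\xi,s])$ with $g(\xi,0)=1$. Write $\iota_v$ for contraction with a row $v$ in the exterior algebra of $V$. Our main examples are
\[
B(\omega,v)=1+(\iota_v\iota_Y\omega)v,\qquad T(\alpha)=1+(\iota_Y\alpha)Y.
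\]
Here the coordinates of $\omega\in\wedge^3V$ and $\alpha\in\wedge^2V$ are the variables $s$, and those of $v$ are the variables $\xi$. For $\omega$ a multiple of $e_1\wedge e_2\wedge e_n$ and $v$ supported on the first two coordinates, $B(\omega,v)$ has the form of the Jacobian of $B(h,f,g)$ in \cite{U}. For $\gamma\in G$ we have $B(\omega,v)^\gamma=B(\gamma^{-1}\omega,v\gamma)$.

We say that an identity holds {\em near $c$} if, for some $L$, it holds in $G_L$ for all values of $\xi$ in $R$ and all values of $s$ in $y_c^LR$.

\begin{theorem}\label{t2}
Every family $g$ has lifts $\hat g_c(\xi,s)\in F$, defined when $s$ is divisible by a high power of $y_c$, with the following properties.

$(a)$ $\widehat{(gh)}_c=\hat g_c\hat h_c$ near $c$.

$(b)$ Near $c$, lifting commutes with each $R$-algebra homomorphism $R[\xi,s]\to R[\xi',s']$ that maps $(s)$ into $(s')$.

$(c)$ Let $\gamma\in G(R[\xi])$. Near $c$, the conjugate of $\hat g_c(\xi,s)$ by any lift of $\gamma(\xi)$ equals $\widehat{(g^\gamma)}_c(\xi,s)$.

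$(d)$ For some $L$ we have $\hat g_c=\hat g_{c'}$ in $G_L$ whenever $s$ is divisible by $(y_cy_{c'})^L$.
\end{theorem}
\Proof Put $P=R[1/y][\xi,s]$. By Lemma \ref{K2}, $g$ has a unique lift $\tilde g\in S(P)$ that is trivial at $s=0$. Values of $\xi$ in $\mathcal R$ and of $s$ in $J$ define a homomorphism $P\to\mathcal A\ltimes J$, which takes $\tilde g$ into $S(J)$. Applying $\varphi$, we obtain an element $g^*(\xi,s)\in\cG$.

This construction is multiplicative, and it is $G$-equivariant by Lemma \ref{equi}. It also commutes with substitutions. Indeed, for $b\in J$ the element $x_{kl}(b)$ acts on $S(J)$ in the same way whether it is taken in $S(J)$ or in $S(\mathcal A)$. So for $p\in(s)$ and $w\in S(P)$, the image of $x_{ij}(p)^w$ in $S(J)$ depends only on the values of $p$ and $w$.

Apply the rewriting of Section 4 to $\tilde g$. It gives a word $w(\xi,s,\rho)$ in letters $x_{ij}(\rho p)$. The same rewriting is valid in $S(J)$. Thus
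\[
g^*(\xi,\rho^qs)=\varphi(w(\xi,s,\rho))
\]
for $\rho\in J$ and all values of $\xi,s$ in $\mathcal R$. For large $N$ and values of $\xi,s$ in $R$, Lemma \ref{roots} gives a meaning to $w(\xi,s,y^N)$ in $G_L$. By Lemma \ref{diag}, for all large $L$ and $N$ it depends only on $\xi$ and $y^{Nq}s$. We define $\hat g_c(\xi,y^{Nq}s)$ to be a word representing it. The termwise values of $\hat g_c$ represent $g^*$. So Lemma \ref{diag} gives $(a)$ and $(b)$.

In the same way we obtain, near $c$,
\[
\hat B_c(\omega,v)^\gamma=\hat B_c(\gamma^{-1}\omega,v\gamma)
\]
for each of the finitely many generators $\gamma$ of $F$. The set of pairs $(\omega,v)$ with $\omega$ divisible by $y^L$ is $G$-invariant. So the identity holds, with one $L$, for all $\gamma\in F$.

The rewriting also expresses the matrix $g(\xi,\rho^qs)$ as a product of matrices $e_{ij}(\rho p)$. Replace $\rho$ by $y^N\rho$ to clear the denominators, and regard $\xi$ and $s$ as parameters. For $j\neq0$ put $\omega=be_c\wedge e_j\wedge e_i$. Then
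\[
e_{ij}(yb)=B(\omega,f_j),\qquad e_{i0}(yb)=B(\omega,f_j+Y)B(-\omega,f_j).
\]
So our family in $\rho$ is a product of substitutions in $B$. Now $(c)$ follows from $(a)$, $(b)$ and the previous paragraph.

If we replace $\rho$ by $y^N\rho^2$ instead, each factor $e_{ij}$ becomes a commutator of two families. The lifts of these families for $c$ and $c'$ differ by elements of the kernel of $G_L\to G$. By $(c)$ with $\gamma=1$, this kernel centralizes the lifts. So the commutators agree, which proves $(d)$. $\Box$

\begin{corollary}\label{glue}
There are $L$ and $N_*$ such that $B(\omega,v)$ and $T(\alpha)$ have lifts $\hat B(\omega,v),\hat T(\alpha)\in G_L$ whenever $\omega$ and $\alpha$ have coefficients in $I^{N_*}$. These lifts agree near each $c$ with those of Theorem \ref{t2} and are additive in $\omega$ and $\alpha$. For $\gamma\in G_L$, $r\in R$ and $\theta\in I^{N_*}\wedge^4V$ they satisfy
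\begin{gather}
\hat B(\omega,v)^\gamma=\hat B(\gamma^{-1}\omega,v\gamma),\qquad\hat T(\alpha)^\gamma=\hat T(\gamma^{-1}\alpha),\label{r1}\\
\hat B(\iota_v\theta,v)=\hat B(\iota_Y\theta,v)=\hat T(\iota_Y\omega)=1,\label{r2}\\
\hat B(\iota_{v'}\theta,v+rv')=\hat B(\iota_{v'}\theta,v)\hat B(-r\iota_v\theta,v').\label{r3}
\end{gather}
\end{corollary}
\Proof All these identities hold for the matrices. By Theorem \ref{t2} they hold near each $c$. By part $(c)$, if a family commutes with a matrix depending polynomially on parameters, then their lifts commute.

In particular, for fixed $v$ the homomorphisms $\hat B_c(\cdot,v)$ on $y_c^L\wedge^3V$ have commuting images. They agree on the pairwise intersections by $(d)$. As $y_1^L,\ldots,y_n^L$ is a regular sequence, they define a homomorphism on $\sum_cy_c^L\wedge^3V\supseteq I^{nL}\wedge^3V$. The same applies to $T$.

The two factors on the right of (\ref{r3}) commute, even for different $\theta$, by part $(c)$ again. So both sides of each identity are additive in $\omega$, $\alpha$ or $\theta$. The identities therefore pass to sums. $\Box$

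\section{Defining relations}

Put $\fa_k=\sum_{j>k}y_jR$. Thus $\fa_0=I$, $\fa_n=0$, and $R/\fa_k=R_k$. For $N\geq N_*$ let $\cN(k,N)\subset G_L$ be generated by all $\hat T(\alpha)$ and all elements
\[
\hat B(\omega,v)^{-1}\hat B(\omega',v'),\qquad\omega,\omega'\in I^N\wedge^3V,\quad(\omega,v)\equiv(\omega',v')\bmod\fa_k .
\]
It is a normal subgroup by (\ref{r1}).

Fix $k\geq1$ and let $V'$ be spanned by the $e_j$ with $j\neq k$. We identify $V'$ with $V/Re_k$. A matrix in $G$ that fixes $e_k$ is determined by its action on this quotient. There is an embedding
\[
\eta:GL_m(R,(y_k))\to G,\qquad1+y_k(a_{ij})\mapsto1+\textstyle\sum_{i,j\neq k}a_{ij}\kappa_{ik}f_j,
\]
such that $\eta(h)$ fixes $e_k$ and induces $h$. For $\beta\in\wedge^2V'$ and a row $v$ with $ve_k=0$ we have
\begin{equation}\label{f10}
\eta(1+y_k(\iota_v\beta)v)=B(e_k\wedge\beta,v).
\end{equation}
The matrix
\[
Q(\beta)=T(\beta)B(y_ke_k\wedge\beta,f_k)=1+(\iota_Y\beta)(Y-y_kf_k)
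\]
fixes $e_k$ and preserves $V'$. Define $\hat Q(\beta)$ by the first expression. We use the same notation over $R$-algebras.

\begin{lemma}\label{factor}
Let $P$ be an $R$-algebra that is a domain with $y_k\neq0$. Let $g=1+y_kA\in G(P)$ and $Ae_k=\iota_Y\alpha$. Let $\beta$ be the part of $\alpha$ not involving $e_k$. Then $g=T(\alpha)Q(-\beta)\eta(h)$ for some $h\in GL_m(P,(y_k))$.
\end{lemma}
\Proof We have $ge_k=T(\alpha)e_k$, so $T(-\alpha)g$ fixes $e_k$. Modulo $e_k$ and $y_k$ it acts as $Q(-\beta)$. Hence $Q(\beta)T(-\alpha)g$ lies in the image of $\eta$. $\Box$

Let $K$ be the kernel of $G_L\to G$. Fix $N\geq N_*$, and let $\fb$ and $H$ be as in Lemma \ref{rel}. There is a homomorphism
\[
H\to G_L,\qquad\langle u,v\rangle\mapsto\hat B(e_k\wedge\beta,v),
\]
where $\beta$ has coefficients in $\fb$ and $\iota_v\beta=u$. Indeed, $v$ is unimodular, so $\beta$ exists, and its choice is irrelevant by (\ref{r2}). The three relations of $H$ follow from additivity, (\ref{r1}) and (\ref{r3}). For the last one write $u=\iota_v\iota_{v'}\omega$ and take $\theta=-e_k\wedge\omega$.

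Let $\cH$ be the image of $H$. By Lemma \ref{rel} and (\ref{f10}), $K\cap\cH$ is a finitely generated abelian group. Put $\cN=\cN(k,N)$ and $\cQ=\hat Q(I^N\wedge^2V')$. Modulo $\cN$ we may apply the retraction $R\to R_k$ to the arguments of $\hat B$. So (\ref{r1}) shows that $\cQ$ normalizes $\cN\cH$, and $\cN\cH\cQ$ is a group.

\begin{lemma}\label{dev}
There is an $N'\geq N$ such that, for all large $L$,
\[
\hat Q(y_kI^{N'}\wedge^2V')\subseteq\cN\cH,\qquad\cN(k-1,N')\subseteq\cN\cH\cQ .
\]
\end{lemma}
\Proof Let $h(\xi,s)$ be as in Lemma \ref{bi}. By that lemma and (\ref{f10}), the family $\eta(h(\xi,s^2))$ is a product of families $B(e_k\wedge\beta,v)$. Here $s$ divides $\beta$, and $v$ is a row of a matrix in $E_m(R[\xi,s])$. By Theorem \ref{t2}, for large $r$ and $L$ we get
\begin{equation}\label{f11}
\widehat{\eta(h)}_c(\xi,y_c^{2r})\in\cN\cH\quad\text{for all $c$ and all values of }\xi .
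\end{equation}
The family $Q(y_ks\beta)$, with the coordinates of $\beta$ as parameters, has the form $\eta(h)$. This gives the first inclusion for $N'\geq2nr$.

Next consider the family
\[
g=B(s\omega,v)^{-1}B(s(\omega+y_k\omega_1),v+y_kv_1)
\]
with parameters $\omega,\omega_1,v,v_1$. It has the form $1+y_kA$, where $s$ divides $A$ and $YA=0$. The Koszul complex gives $Ae_k=\iota_Y\alpha$ with $\alpha$ divisible by $s$. By Lemma \ref{factor}, Theorem \ref{t2} and (\ref{f11}), all elements $\hat g_c(\xi,y_c^{2r})$ lie in $\cN\cH\cQ$ for large $r$ and $L$. By (\ref{r1}) they generate a normal subgroup $\cN'$.

Take a generator $\hat B(\omega,v)^{-1}\hat B(\omega',v')$ of $\cN(k-1,N')$, where $N'>2nr$. Modulo $\cN$ we may assume that its arguments have coefficients in $R_k$. Then $y_k$ divides $v'-v$, and
\[
\omega=\textstyle\sum_cy_c^{2r}\omega_c,\qquad\omega'-\omega=y_k\sum_cy_c^{2r}\omega_c'.
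\]
By additivity, the generator lies in $\cN'$. $\Box$

{\sl Proof of Theorem \ref{t1}.} Put $N_n=N_*$. For $k=n,\ldots,1$ let $N_{k-1}$ be the number $N'$ given by Lemma \ref{dev} for $N=N_k$. Fix $L$ large enough for all these steps, and put
\[
\cM_k=\prod_{j\geq k}\cN(j,N_j).
\]

$(a)$ We show that $K\cap\cM_0$ is polycyclic.

The group $\cM_n$ consists of the $\hat T(\alpha)$. By (\ref{r2}), $K\cap\cM_n$ is a quotient of
\[
\{\alpha\in I^{N_*}\wedge^2V\mid\iota_Y\alpha=0\}\,/\,\iota_Y(I^{N_*}\wedge^3V).
\]
This finitely generated $R$-module is killed by $I$, because
\begin{equation}\label{f12}
y_j\alpha=\iota_Y(e_j\wedge\alpha)+e_j\wedge\iota_Y\alpha .
\end{equation}
So it is a finitely generated abelian group.

Let $k\geq1$, $N=N_k$ and $N'=N_{k-1}$. By Lemma \ref{dev}, $\cM_{k-1}\subseteq\cM_k\cH\cQ$. It remains to show that $(K\cap\cM_k\cH\cQ)/(K\cap\cM_k)$ is polycyclic.

Let $w=\mu\hat h\hat Q(\beta)\in K$, where $\mu\in\cM_k$ and $\hat h\in\cH$ lifts $\eta(h)$. Modulo $\fa_k$, the matrix of $\mu$ has the form $1+zY$. It fixes $e_k$, since the other two factors do. Hence $z\equiv0$ and
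\begin{equation}\label{f13}
\eta(h)Q(\beta)\equiv1\bmod\fa_k .
\end{equation}
Reducing modulo $e_k$ and $\fa_{k-1}$, we see that $\beta$ lies in
\[
Z_1=\{\beta\in I^N\wedge^2V'\mid\iota_Y\beta\in\fa_{k-1}V'\}.
\]
For $k=1$ this condition is automatic. Put
\[
Z_0=\iota_Y(I^{N'}\wedge^3V')+\fa_{k-1}I^{N'}\wedge^2V'.
\]
By (\ref{f12}), $I^{N'+1}Z_1\subseteq Z_0$, so $Z_1/Z_0$ is a finitely generated abelian group.

For $\omega\in I^{N'}\wedge^3V'$ we have $e_k\wedge\iota_Y\omega=(y_k\iota_{f_k}-\iota_Y)(e_k\wedge\omega)$. So $\hat Q(\iota_Y\omega)=1$ by (\ref{r2}). Together with Lemma \ref{dev} and the definition of $\cN$, this gives $\hat Q(Z_0)\subseteq\cM_k\cH$. Thus $(K\cap\cM_k\cH\cQ)/(K\cap\cM_k\cH)$ is a finitely generated abelian group.

If $\beta=0$, then (\ref{f13}) gives $h=1$, since $h$ has coefficients in $R_k$. Therefore $K\cap\cM_k\cH=(K\cap\cM_k)(K\cap\cH)$. The last factor is a finitely generated abelian group, and $(a)$ is proved.

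$(b)$ Let $G_*$ be the image of $\cM_0$ in $G$. We show that $G/G_*$ is polycyclic.

The group $G_*$ contains all $T(\alpha)$ and $B(\omega,v)$ with $\alpha,\omega$ over $I^{N_0}$. Let $G^{(k)}$ be the congruence subgroup of $G$ modulo $\fa_k$. Then $G^{(0)}=G$ and $G^{(n)}=1$. It is enough to show that $G^{(k-1)}$ has polycyclic image in $G/G^{(k)}G_*$.

We may restrict ourselves to the elements $g\equiv1\bmod I^2$, since the quotient by their subgroup is finitely generated abelian. Modulo $\fa_k$, such a $g$ equals $1+y_kA$, where $A$ has coefficients in $I\cap R_k$ and $YA=0$. Over $R_k$, the column $Ae_k$ has the form $\iota_Y\alpha$. For its first $k$ coordinates this follows from the Koszul complex. For the others use $\iota_Y(e_i\wedge e_j)=y_ie_j$, where $i\leq k<j$.

By Lemma \ref{factor}, $g$ lies modulo $G^{(k)}$ in the product
\[
T(\wedge^2V)\cdot\eta(GL_m(R_k,(y_k)))\cdot Q(\wedge^2V').
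\]
Modulo $G^{(k)}$, each factor normalizes the product of the preceding ones. Modulo $G_*$, the first and the third are finitely generated abelian groups. The second is polycyclic modulo $G_*$ by Lemma \ref{rel}$(a)$ and (\ref{f10}), since its determinants are powers of $t_k$. This proves $(b)$.

$(c)$ The finitely generated group $G_L/\cM_0$ maps onto the finitely presented group $G/G_*$. So the kernel $K\cM_0/\cM_0$ is the normal closure of finitely many elements. Choose their representatives in $K$, and add a finite generating set of $K\cap\cM_0$, which exists by $(a)$. The normal closure of this finite set in $G_L$ is $K$. Hence $G=G_L/K$ is finitely presented. $\Box$

\begin{thebibliography}{99}

\bibitem{Ba} S. Bachmuth, Automorphisms of free metabelian groups. Trans. Amer. Math. Soc. 118 (1965), 93--104.

\bibitem{BM82} S. Bachmuth, H. Mochizuki, The nonfinite generation of $\Aut(G)$, $G$ free metabelian of rank 3. Trans. Amer. Math. Soc. 270 (1982), 693--700.

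\bibitem{BM85} S. Bachmuth, H. Mochizuki, $\Aut(F)\to\Aut(F/F'')$ is surjective for free group $F$ of rank $\geq4$. Trans. Amer. Math. Soc. 292 (1985), 81--101.

\bibitem{BMS} G. Baumslag, A.G. Myasnikov, V. Shpilrain, Open problems in combinatorial group theory. Contemp. Math. 296 (2002), 1--38. Online list: shpilrain.ccny.cuny.edu/gworld/problems/probmet.html.

\bibitem{BE} D.E.-C. Ben-Ezra, The IA-congruence kernel of high rank free metabelian groups. arXiv:1707.09854.

\bibitem{Bh} C. Bhaumik, Stability for $K_2$ functor of simply-laced Chevalley groups over Laurent polynomial rings. arXiv:2611.37803.

\bibitem{BL} R. Brown, J.-L. Loday, Van Kampen theorems for diagrams of spaces. Topology 26 (1987), 311--335.

\bibitem{BKW} K.-U. Bux, R. K\"ohl, S. Witzel, Higher finiteness properties of reductive arithmetic groups in positive characteristic: the Rank Theorem. Ann. of Math. 177 (2013), 311--366.

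\bibitem{Ch} O. Chein, IA automorphisms of free and free metabelian groups. Comm. Pure Appl. Math. 21 (1968), 605--629.

\bibitem{DP} M. Day, A. Putman, On the second homology group of the Torelli subgroup of $\Aut(F_n)$. Geom. Topol. 21 (2017), 2851--2896.

\bibitem{DM} A. Devillers, B. M\"uhlherr, On the simple connectedness of certain subsets of buildings. Forum Math. 19 (2007), 955--970.

\bibitem{Er} M. Ershov, On finite presentability of some partial Torelli subgroups of $\Aut(F_n)$. arXiv:2601.01377.

\bibitem{vdK76} W. van der Kallen, Injective stability for $K_2$. Ann. Sci. \'Ecole Norm. Sup. 9 (1976), 503--515.

\bibitem{vdK77} W. van der Kallen, Another presentation for Steinberg groups. Indag. Math. 39 (1977), 304--312.

\bibitem{KM97} S. Krsti\'c, J. McCool, The non-finite presentability of $\IA(F_3)$ and $GL_2(\Z[t,t^{-1}])$. Invent. Math. 129 (1997), 595--606.

\bibitem{KM99} S. Krsti\'c, J. McCool, Presenting $GL_n(k\langle T\rangle)$. J. Pure Appl. Algebra 141 (1999), 175--183.

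\bibitem{LS} A. Lavrenov, S. Sinchuk, On centrality of even orthogonal $K_2$. J. Pure Appl. Algebra 221 (2017), 1134--1145.

\bibitem{LSV} A. Lavrenov, S. Sinchuk, E. Voronetsky, On the $\mathbb A^1$-invariance of $K_2$ modeled on linear and even orthogonal groups. arXiv:2110.11087.

\bibitem{Lo} J.-L. Loday, Cohomologie et groupe de Steinberg relatifs. J. Algebra 54 (1978), 178--202.

\bibitem{Ma} W. Magnus, \"Uber $n$-dimensionale Gittertransformationen. Acta Math. 64 (1935), 353--367.

\bibitem{Ni} J. Nielsen, Die Isomorphismengruppe der freien Gruppen. Math. Ann. 91 (1924), 169--209.

\bibitem{Ro} V.A. Roman'kov, Automorphism groups of free metabelian groups (Russian). Problems of relationships of abstract and applied algebra, Novosibirsk, 1985, 53--80.

\bibitem{Sa} T. Satoh, The kernel of the Magnus representation of the automorphism group of a free group is not finitely generated. arXiv:0910.0386.

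\bibitem{Su} A.A. Suslin, On the structure of the special linear group over polynomial rings. Math. USSR Izv. 11 (1977), 221--238.

\bibitem{Tu} M.S. Tulenbaev, The Steinberg group of a polynomial ring. Math. USSR Sb. 45 (1983), 139--154.

\bibitem{U} U. Umirbaev, Automorphisms of free metabelian Lie algebras, I. arXiv preprint, 2024.

\bibitem{Va} L.N. Vaserstein, On the normal subgroups of $GL_n$ over a ring. Lecture Notes in Math. 854, Springer, 1981, 456--465.

\bibitem{Vo} E. Voronetsky, Centrality of $K_2$-functor revisited. arXiv:2004.08551.

\end{thebibliography}
\end{document}
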